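# Replacing matter by gravitational waves: the reverse Burnett conjecture up to conjugate points, and obstruction-free gluing for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every smooth solution of the Einstein–massless Vlasov system is a weak limit of smooth vacuum spacetimes, for as long as its matter geodesics have no conjugate points. In particular this holds locally for every solution. No symmetry, smallness or gauge condition is assumed. We also prove that vacuum initial data sets of any size can be glued in vacuum whenever they can be glued using matter that obeys the dominant energy condition, strictly at one point.

## 1. Introduction

### 1.1. Known results

Mao, Oh and Tao [MOT], sharpening Czimek and Rodnianski [CR], glue almost flat vacuum data whose charges satisfy inequalities such as $\Delta E>|\Delta P|$. This is possible because gravitational waves act like matter. The underlying question is which matter they can replace.

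For spacetimes, Burnett [B] proposed that every solution of the Einstein–massless Vlasov system is a limit of vacuum solutions. In the formulation of [T2], the metrics should converge locally uniformly and their derivatives weakly in $L^2_{\rm loc}$. The best results on this *reverse Burnett conjecture* are the following (see also the survey [HL3]).

* Huneau and Luk treat small $\mathbb U(1)$-symmetric solutions, with null dust [HL1] and with Vlasov matter [HL2].
* Luk and Rodnianski [LR] treat two null dusts locally, without symmetry or smallness.
* Touati [T2] treats finitely many null dusts without symmetry, near Minkowski space and with almost planar phases.

The Vlasov case without symmetry is stated as open in [HL2] and [T2].

For initial data, [CR] and [MOT] are perturbative. Kehle–Unger [KU] and Czimek [C] prove non-perturbative characteristic gluing theorems between particular Minkowski, Schwarzschild and Kerr spheres. Wan [W] approximates metrics of nonnegative scalar curvature by scalar-flat ones, using a conformal correction.

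### 1.2. New results

All objects are smooth. A *slab* is a region $M=\{0\le t\le\tau\}\cong[0,\tau]\times\Sigma$ of a globally hyperbolic four-dimensional spacetime, where the level sets $\Sigma_t$ are connected spacelike Cauchy hypersurfaces. We write $\Sigma=\Sigma_0$.

The Einstein–massless Vlasov system is
$$\mathrm{Ric}(g)=T,\qquad T_x=\int f(x,p)\,p\otimes p\;d\mu_x(p).$$
The integral is over the future null cone without its vertex, with the invariant measure. The function $f\ge0$ is invariant under the geodesic flow and has compact support over compact subsets of $M$.

**Theorem 1.** *Let $(g,f)$ solve this system on a slab $M$. Assume that no null geodesic in the support of $f$ has a point in $M$ conjugate to its point on $\Sigma$.*

*(a) For every compact $\mathcal K\subset M$ there are vacuum metrics $g_j$ near $\mathcal K$ such that $g_j\to g$ uniformly and $\partial g_j\rightharpoonup\partial g$ weakly in $L^p$ for every $p<\infty$.*

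*(b) If $\operatorname{supp}T\cap\Sigma$ is a compact subset of a connected open set $\Omega\subset\Sigma$, then the $g_j$ can be taken vacuum on all of $M$ and equal to $g$ outside $J^+(\Omega)$.*

Every point has a globally hyperbolic neighbourhood without conjugate points. So **the reverse Burnett conjecture holds locally for every smooth solution**.

The theorem also applies to the radiation universes $r(t)^2(-dt^2+\gamma_c)$. Here $\gamma_c$ is a closed space form of curvature $c=1,0,-1$, the scale factor is $r=\sin t,\ t,\ \sinh t$ respectively, and $f$ is isotropic. Conjugate points would require $c=1$ and a time interval of length $\pi$. So each of these universes is a limit of vacuum spacetimes on every compact time interval of its life.

For null dust we get pointwise bounds.

**Theorem 2.** *On a slab $M$, let $\mathrm{Ric}(g)=T=\sum_{A=1}^Na_A^2\,du_A^2$. Assume that $u_A$ is defined near $\operatorname{supp}a_A$, that $\nabla u_A$ is future null, and that $2\nabla u_A\cdot\nabla a_A+a_A\Box u_A=0$. Assume $du_A\wedge du_B\ne0$ on $\operatorname{supp}a_A\cap\operatorname{supp}a_B$ for $A\ne B$. Then for small $\lambda>0$ there are vacuum metrics with*
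$$|g_\lambda-g|+\lambda|\nabla g_\lambda|+\lambda^2|\nabla^2g_\lambda|\le C\lambda\tag{1.1}$$

*(a) near any given compact set, if $\Sigma$ is noncompact;*

*(b) on all of $M$, and equal to $g$ outside $J^+(\Omega)$, if $\Omega$ is as in Theorem 1(b) and $T$ is positive definite at some point of $\Sigma$.*

For initial data $(\gamma,k)$, define the section of $\mathbb E=\mathbb R\oplus T^*\Sigma$
$$\Phi(\gamma,k)=(\mu,J)=\big(\tfrac12(R_\gamma+(\operatorname{tr}k)^2-|k|^2),\ \operatorname{div}k-d\operatorname{tr}k\big).$$

**Theorem 3.** *Let $(\gamma,k)$ be data on a three-manifold, with $(\mu,J)$ compactly supported in a connected open set $\Omega$. Assume $\mu\ge|J|$, with strict inequality at some point. Then there are vacuum data $(\gamma_j,k_j)$ equal to $(\gamma,k)$ outside $\Omega$. Moreover $\gamma_j\to\gamma$ uniformly and $(\partial\gamma_j,k_j)\to(\partial\gamma,k)$ weak-$*$ in $L^\infty$.*

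Thus any interpolation between vacuum regions that obeys this energy condition can be made vacuum. There is no assumption on size, topology or Killing fields. Unlike [MOT], we do not get closeness in $H^s$ for $s>3/2$.

For example, apply the theorem to $k=0$ and $\gamma=(1-2m(r)/r)^{-1}dr^2+r^2g_{S^2}$ with $m'\ge0$. It glues Schwarzschild data of masses $m_1<m_2$ across any shell $0<r_1<r<r_2$ with $2m_i<r_i$.

**What is not proved.** We do not continue past conjugate points. In Theorem 1 the derivatives are bounded in every $L^p$ with $p<\infty$, but we do not bound them in $L^\infty$.

### 1.3. Method and conventions

Three points remove the smallness assumptions.

1. Varying the wave amplitudes removes the cokernel of the constraints, so they can be solved with prescribed support on an oscillating background (§3).
2. The multiphase expansion can be solved to every order with finitely many harmonics, because the self-interaction of a wave is nilpotent (§5, Step 3).
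3. Phase shifts approximately solve the linearized equation. Subtracting modulated phase shifts gives an estimate uniform in the frequency (§5, Step 6).

We borrow several ideas. The conic kernels come from [MT, MOT], and Lemma 2.1 is close to results of [IMOT]. Rescaling the phases, and approximating Vlasov matter by dust, come from [HL1, HL2]. The commutator $[L,\Box]$ together with a frequency cutoff is used in [T1, T2]. The first step in the proof of Theorem 3 follows an idea of Corvino–Huang [CH].

We write $\ell(\cdots)$ for a pointwise linear expression with smooth coefficients. The future unit normal of $\Sigma$ is $\mathbf n$, and $k=\frac12\mathcal L_{\mathbf n}g$. For a symmetric tensor $X$ put $X^\perp=(X(\mathbf n,\mathbf n),X(\mathbf n,\cdot)|_{T\Sigma})$, so that $\Phi=\mathrm{Ein}^\perp$. We use the standard theory of quasilinear wave equations, and the Moser, Kato–Ponce and Friedrichs estimates [R, Ta].

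## 2. The constraints with prescribed support

In §§2–3, $\Sigma$ is closed and carries data $(\gamma,k)$. The set $\Omega$ is connected and open, with smooth and possibly empty boundary. Let $\mathcal Y^s$ be the space of $H^s$ sections of $\mathbb E$ supported in $\overline\Omega$. Let $\mathcal X^s$ be the space of pairs $(h,\kappa)\in H^{s+2}\times H^{s+1}$ of symmetric tensors supported in $\overline\Omega$. Put
$$\mathsf P(h,\kappa)=\big(\tfrac12\operatorname{div}\operatorname{div}(h-\gamma\operatorname{tr}h),\ \operatorname{div}(\kappa-\gamma\operatorname{tr}\kappa)\big).$$
Call $P$ *admissible* if $P=\mathsf P+\ell(h,\nabla h,\kappa)$. The linearization of $\Phi$ is admissible.

**Lemma 2.1.** *Let $P$ be admissible and let $O\subset\Omega$ be open and nonempty.*

*(i) There are $S:\mathcal Y^s\to\mathcal X^s$ and a finite-rank $B:\mathcal Y^s\to C_c^\infty(O)$, bounded for all $s\in\mathbb R$ and independent of $s$, with $PS+B=I$.*

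*(ii) There is $\epsilon_0>0$ with the following property. Let $s\ge3$, $f\in\mathcal Y^s$, $(h,\kappa)=Sf$, and $a\in H^{s+1}$ with $|a|\le\epsilon_0$. If $f+a\cdot(\nabla^2h,\nabla\kappa)\in H^{s+1}$, then $f\in H^{s+1}$.*

*Proof.* Suppose a distribution $y=(N,X)$ solves $P^*y=0$ in $\Omega$. Removing traces gives $\nabla^2N=\ell(y,\nabla y)$ and $\nabla_{(i}X_{j)}=\ell(y)$. Differentiating the second equation gives $\nabla^2y=\ell(y,\nabla y)$. So $y$ is smooth and solves a linear ODE along curves. In particular, $y=0$ in $\Omega$ if $y=0$ in $O$.

Let $\varphi$ be a smooth function of integral one supported in a small cap of $S^2$. As in [MOT, Lemma 2.5], put
$$K^{ij}=\varphi(x/|x|)\,x^ix^j/|x|^3,\qquad K^{ij}_l=\delta^j_l\partial_mK^{im}+\delta^i_l\partial_mK^{jm}-\partial_lK^{ij}.$$
Then $\partial_i\partial_jK^{ij}=\delta_0$ and $\partial_iK^{ij}_l=\delta^j_l\delta_0$. In any chart, after an algebraic change of unknowns, the principal part of $P$ consists of these two divergences.

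Cover $\overline\Omega$ by interior charts and by charts in which $\Omega=\{x^3>0\}$. Take the cap inside $\{x^3>0\}$, cut the kernels off to a small ball, and patch the convolutions with a partition of unity. This gives a pseudodifferential operator $S_0:\mathcal Y^s\to\mathcal X^s$ with $PS_0=I+E$, where $E:\mathcal Y^s\to\mathcal Y^{s+1}$.

So $I+E$ is Fredholm. Its kernel, and the annihilator $\mathcal Z$ of its range, do not depend on $s$. Since $C_c^\infty(\Omega)$ is dense in $\mathcal Y^s$, the elements of $\mathcal Z$ are distributions on $\Omega$. By the first paragraph, no nonzero element annihilates $PC_c^\infty(\Omega)+C_c^\infty(O)$. Hence this space contains elements $f_i=Pv_i+b_i$ dual to a basis $y_i$ of $\mathcal Z$.

Let $\mathcal Gf$ be the solution of $(I+E)\mathcal Gf=f-\sum y_i(f)f_i$ orthogonal to the kernel. Then (i) holds with
$$Sf=S_0\mathcal Gf+\sum y_i(f)v_i,\qquad Bf=\sum y_i(f)b_i.$$

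Since $\mathcal G-I$ gains a derivative, we may replace $S$ by $S_0$ in (ii). Then $(I+a\Psi)f\in H^{s+1}$, where $\Psi$ is a fixed operator of order zero. Choose $\epsilon_0$ so that $a\Psi$ has norm at most $\frac12$ on $L^2$. Commuting with $(1-\Delta)^{(s+1)/2}$ gives
$$\|a\Psi v\|_{s+1}\le\tfrac12\|v\|_{s+1}+C\|v\|_s.$$
By interpolation and the method of continuity, $I+a\Psi$ is invertible on $H^{s+1}$. It is injective on $L^2$, so $f\in H^{s+1}$. ∎

**Lemma 2.2.** *Let $\Xi_j(x,\gamma',Y)\in\mathbb E_x$ be smooth functions of $x$, of a metric $\gamma'$ on $T_x\Sigma$, and of $Y\in\mathbb E_x$, converging in $C^\infty_{\rm loc}$ to $\Xi$. Assume that $\Xi(\cdot,\gamma,0)=\Phi(\gamma,k)$, that the same holds for $\Xi_j$ outside $\Omega$, and that $\partial_Y\Xi(\cdot,\gamma,0)$ is invertible on a nonempty open set $O\subset\Omega$.*

*Then for large $j$ there are smooth solutions of $\Phi(\gamma_j,k_j)=\Xi_j(\cdot,\gamma_j,Y_j)$. They converge to $(\gamma,k,0)$ in $C^\infty$, equal it outside $\Omega$, and have $Y_j\in C_c^\infty(O)$.*

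*Proof.* Apply Lemma 2.1 to $P=d\Phi-\partial_{\gamma'}\Xi$. Substitute $(\gamma_j,k_j)=(\gamma,k)+Sf$ and $Y_j=-(\partial_Y\Xi)^{-1}Bf$. For the limiting equation, $f=0$ is a solution and the derivative there is the identity. The inverse function theorem gives locally unique solutions $f_j\to0$ in each $\mathcal Y^s$, $s\ge3$. The equation has the form in Lemma 2.1(ii), so $f_j$ is smooth for large $j$. ∎

## 3. Oscillating initial data

### 3.1. Profiles

Fix $a_A\in C_c^\infty(\Omega)$ with supports $K_A$, for $1\le A\le N$. Fix functions $\phi_A$ near $K_A$ with $d\phi_A\neq0$.

A *profile* is a real finite sum $X=\sum_{m\in\mathbb Z^N}X_m(x)e^{im\cdot\theta}$ of tensor fields, where $X_m$ is supported in $K_A$ whenever $m_A\ne0$. We use the following terms.

* The *degree* of $X$ is the largest $|m|_1$ that occurs, and its *mean* is $\langle X\rangle=X_0$.
* The *pure part* $X^A$ consists of the modes in which $m_A$ is the only nonzero entry.
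* Modes with at least two nonzero entries are *mixed*.

A product of two pure profiles with different indices is mixed. We write $\partial_A=\partial/\partial\theta_A$, and use a prime for this derivative on pure profiles.

An *expansion* is a power of $\lambda$ times a smooth function of $(x,\theta,\lambda)$ that is independent of $\theta_A$ outside $K_A$ and whose Taylor coefficients in $\lambda$ are profiles. We evaluate expansions at $\theta=\phi/\lambda$, so differentiation becomes
$$D=\nabla+\lambda^{-1}\sum d\phi_A\,\partial_A.$$
One may equally evaluate at $\theta=\phi/\lambda+\mathrm{const}$. Hence the identities of differential geometry hold for expansions.

Replace $(\phi_A,a_A)$ by $(R^A\phi_A,R^{-A}a_A)$. This preserves
$$\mathfrak t_A=a_A^2\big(|d\phi_A|^2,\,-|d\phi_A|\,d\phi_A\big).$$
Given $d$, for large $R$ we have
$$m\cdot d\phi\ne0\quad\text{on }\bigcap_{m_A\ne0}K_A,\qquad 0<|m|_1\le d,\tag{3.1}$$
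because the largest index dominates. Each construction below uses finitely many profiles, with degrees bounded independently of $R$. We fix $d$, and then $R$, accordingly at the outset.

Choose trace-free symmetric tensors $e_{A,l}$ that annihilate $\nabla\phi_A$ and satisfy $\sum_l|e_{A,l}|^2=1$ on $K_A$. One tensor suffices if $\phi_A$ is defined on a ball. Set
$$F_A=\sqrt8\,a_A\sum_l l^{-1}e_{A,l}\sin l\theta_A,\qquad\text{so that}\quad\langle|F_A'|^2\rangle=4a_A^2.$$
*Oscillating data* are expansions $z=(\Gamma,\mathrm K)$, equal to $(\gamma,k)$ outside $\Omega$, of the form
$$\Gamma=\gamma+\lambda\Big(\gamma_1(x)+\sum F_A\Big)+O(\lambda^2),\qquad \mathrm K=k-\tfrac12\sum|d\phi_A|F_A'+O(\lambda).$$

With $\xi=m\cdot d\phi$, we have
$$\mathsf P(\lambda^2\alpha e^{im\cdot\theta},\lambda\beta e^{im\cdot\theta})=\Big(\tfrac12(|\xi|^2\operatorname{tr}\alpha-\alpha(\xi,\xi)),\ i(\beta(\xi,\cdot)-\xi\operatorname{tr}\beta)\Big)e^{im\cdot\theta}+O(\lambda).\tag{3.2}$$
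The leading term is surjective in $(\alpha,\beta)$ when $\xi\ne0$.

**Lemma 3.1.** *Let $z$ be oscillating data.*

*(i) $\Phi(z)=O(1)$ and $\langle\Phi(z)\rangle=\Phi(\gamma,k)-\sum\mathfrak t_A+O(\lambda)$.*

*(ii) Let $\dot z=(h+\lambda\alpha+O(\lambda^2),\ \kappa+\beta+O(\lambda))$, where $h,\kappa$ are independent of $\theta$ and $\alpha,\beta$ have mean zero. For $j\ge1$,*
$$\langle\Phi(z+\lambda^j\dot z)-\Phi(z)\rangle=\lambda^j\langle d\Phi_z\dot z\rangle+O(\lambda^{j+1}).$$
*Suppose $(\alpha,\beta)=\ell(h)+\sum b_A(x)(F_A,-\frac12|d\phi_A|F_A')$, where the coefficients of $\ell$ are mean-zero profiles. Then*
$$\langle d\Phi_z\dot z\rangle=P(h,\kappa)-2\sum b_A\mathfrak t_A+O(\lambda)$$
*for an admissible $P$.*

*Proof.* In a chart, put $\zeta=(D\Gamma,\mathrm K)$. Then $\Phi=D_i(\mathsf A^i(\Gamma)\zeta)+\mathsf q_\Gamma(\zeta,\zeta)$, with $\mathsf A^i$ linear and $\mathsf q$ quadratic in $\zeta$. The $\lambda^{-1}$ term vanishes by (3.2), since $F_A$ is transverse and trace-free. Also
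$$\langle\Phi\rangle=\partial_i\langle\mathsf A^i(\Gamma)\zeta\rangle+\langle\mathsf q_\Gamma(\zeta,\zeta)\rangle,\tag{3.3}$$
and the right side contains no negative power of $\lambda$.

At $\lambda=0$ we have $\zeta=(\partial\gamma,k)+\sum\zeta_A$, where $\zeta_A=(d\phi_A\otimes F_A',-\frac12|d\phi_A|F_A')$. So (3.3) has leading term $\Phi(\gamma,k)+\sum\langle\mathsf q_\gamma(\zeta_A,\zeta_A)\rangle$.

The last terms are algebraic. We may therefore compute them with $\gamma$ Euclidean, $k=0$, $\phi=|d\phi|x^3$, and $F$ independent of $x$. The planes $x^3=\mathrm{const}$ are then flat, with second fundamental form $\mathrm{II}=\frac12|d\phi|F'=-\mathrm K$. Up to $x^3$-derivatives and $O(\lambda)$,
$$2\mu=-|\mathrm{II}|^2-|\mathrm K|^2,\qquad J=-(\mathrm{II}\cdot\mathrm K)\,dx^3.$$
Hence $\langle\mathsf q_\gamma(\zeta_A,\zeta_A)\rangle=-\mathfrak t_A$, which proves (i).

In (ii), $(\Gamma,\zeta)$ changes by $O(\lambda^j)$, so the first claim follows from (3.3). The linearization of (3.3) at $\lambda=0$ is $d\Phi_{(\gamma,k)}(h,\kappa)$ plus terms algebraic in $h,\alpha,\beta$. The term with $b_A$ rescales $\zeta_A$, so it contributes $-2b_A\mathfrak t_A$. ∎

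### 3.2. Exact solutions

Assume from now on that **the $\mathfrak t_A$ span $\mathbb E_x$ at some point**. Take for $O$ a neighbourhood on which four of them form a basis. Then Lemma 2.1 solves
$$P(h,\kappa)-2\sum b_A\mathfrak t_A=f\tag{3.4}$$
with $(h,\kappa)=Sf$, and with $b_A\in C_c^\infty(O)$ given by a finite-rank operator applied to $f$.

**Proposition 3.2.** *There is an absolute constant $M_0$ with the following property. Let $z_\lambda$ be oscillating data evaluated at $\theta=\phi/\lambda$, with $\lambda$ small. If $r\in\mathcal Y^3$ is smooth and $\|r\|_3\le\lambda^{2M_0}$, then there is a smooth $v\in\mathcal X^3$ with*
$$\Phi(z_\lambda+v)=\Phi(z_\lambda)+r,\qquad\|v\|_{\mathcal X^3}\le\lambda^{-M_0}\|r\|_3.$$

*Proof.* The linearization has the form
$$d\Phi_z(h,\kappa)=\mathsf P(h,\kappa)+O(\lambda)(\nabla^2h,\nabla\kappa)+O(1)(h,\nabla h,\kappa)+\lambda^{-1}\sum\ell_A(h),$$
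where $\ell_A$ has pure coefficients. By (3.2) there are mean-zero profiles of linear maps $\alpha,\beta$ such that $\mathsf P(\lambda\alpha h,\beta h)$ cancels the last term to leading order.

Let $P$ be the corresponding operator in Lemma 3.1(ii). Solve (3.4) and put
$$S_\lambda f=(h+\lambda\alpha h,\ \kappa+\beta h)+\sum b_A\big(\lambda F_A,-\tfrac12|d\phi_A|F_A'\big).$$
Then $d\Phi_zS_\lambda=I+E_\lambda$, where $E_\lambda f$ is a sum of terms of two kinds:

* a mean-zero profile times $(h,\nabla h,\kappa,b,\nabla b)$;
* an $O(\lambda)$ expansion times these quantities or $(\nabla^2h,\nabla\kappa,\nabla^2b)$.

If $d\psi\ne0$ on $\operatorname{supp}c$, then
$$\Big|\int ce^{i\psi/\lambda}y_1y_2\Big|\lesssim\lambda^{1/2}\|y_1\|_{1/2}\|y_2\|_{1/2}.$$
To see this, mollify $y_1,y_2$ at scale $\lambda$ and integrate by parts once. By (3.1), this bounds terms of the first kind in $H^{-1/2}$ by $C\lambda^{1/2}\|f\|_{-1/2}$.

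An $O(\lambda)$ expansion has multiplier norm $O(\lambda)$ on $L^2$ and $O(1)$ on $H^{\pm1}$, hence $O(\lambda^{1/2})$ on $H^{-1/2}$. Therefore
$$\|E_\lambda f\|_{-1/2}\lesssim\lambda^{1/2}\|f\|_{-1/2},\qquad\|E_\lambda f\|_3\lesssim\lambda\|f\|_3+\lambda^{-3}\|f\|_2,$$
where the second estimate is the Leibniz rule. By interpolation and the method of continuity, $I+E_\lambda$ is invertible on $\mathcal Y^3$, with inverse of norm at most $\lambda^{-11}$.

On a ball of radius $\lambda^{C}$, the map $f\mapsto\Phi(z_\lambda+S_\lambda f)-\Phi(z_\lambda)\in\mathcal Y^3$ has second derivative at most $\lambda^{-C}$, for an absolute constant $C$. The contraction principle gives $v=S_\lambda f$. Lemma 2.1(ii) shows that $f$ is smooth. ∎

### 3.3. Proof of Theorem 3

Shrink $\Omega$ to a precompact connected smooth domain containing $\operatorname{supp}(\mu,J)$. Embed a neighbourhood of $\overline\Omega$ in a closed manifold, and extend the data. All equations below are imposed on that neighbourhood only.

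*Step 1: reduction to $\Phi=\sum\mathfrak t_A$.* Take $\chi\in C_c^\infty(\Omega)$ equal to $1$ on $\operatorname{supp}(\mu,J)$. Take $O$ with $\mu>|J|$ on $\overline O$. Let $I_{\gamma'}$ act on $\mathbb E$ as the identity on $\mathbb R$ and as the positive symmetric isometry $(T^*\Sigma,\gamma)\to(T^*\Sigma,\gamma')$. Apply Lemma 2.2 with
$$\Xi_j=I_{\gamma'}\big((\mu+j^{-1}\chi^2,J)+Y\big).$$
After a $C^\infty$-small change inside $\Omega$, we get $\Phi=\chi^2(\mu',J')$ with $\mu'>|J'|$.

At each point, $-J'/\mu'$ lies in the interior of a tetrahedron whose vertices are unit covectors. So on a small ball, $(\mu',J')$ is a combination of four fields $(|d\phi|^2,-|d\phi|d\phi)$ with smooth positive coefficients. Refine these balls to a finite cover of $\operatorname{supp}\chi$ of multiplicity at most four. A partition of unity by squares gives $\Phi=\sum\mathfrak t_A$. The $\mathfrak t_A$ span at some point, and at most sixteen are nonzero at any point.

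*Step 2: formal solution.* Start with any oscillating data. Suppose $\Phi(z)=O(\lambda^j)$, and let $f$ be the mean of the $\lambda^j$ coefficient.

If $j=0$, then $f=0$ by Lemma 3.1(i). If $j\ge1$, subtract $\lambda^jS_\lambda f$ from $z$. This changes $\Phi$ by $O(\lambda^j)+O(\lambda^{2j-1})$, and it removes the mean by Lemma 3.1(ii). In both cases, remove the other modes of order $\lambda^j$ by adding a term $(\lambda^{j+2}\alpha,\lambda^{j+1}\beta)$ and using (3.2). Now $\Phi(z)=O(\lambda^{j+1})$.

*Step 3: exact solution.* After a fixed number of steps, Proposition 3.2 with $r=-\Phi(z_\lambda)$ gives vacuum data equal to $(\gamma,k)$ outside $\Omega$. As $\lambda\to0$, the metrics converge uniformly and the second fundamental forms converge weakly.

Since $|a_A\,d\phi_A|^2\le\mu$ and at most sixteen terms overlap, $|\partial\gamma_\lambda|+|k_\lambda|\le C+o(1)$. The constant $C$ is uniform in the approximation made in Step 1. A diagonal sequence completes the proof. ∎

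## 4. Spacetime preliminaries

In §§4–6, $M$ is a slab with $\Sigma$ closed, $\Omega$ is as in §2, and $\mathcal K\subset M$ is compact. We write $\|\cdot\|_s$ for the $H^s(\Sigma_t)$ norm. We put $\bar\partial v=(v,\nabla v)$, which includes the time derivative, and
$$[v]_s=\|\bar\partial v\|_s+\|\Box v\|_s.$$

### 4.1. The reduced equation

We are given a metric $g$ and a trace-free tensor $T$ such that $\Theta:=\mathrm{Ric}(g)-T$ vanishes near $J^-(\mathcal K)$. Allowing $\Theta\ne0$ elsewhere will let us localize. With $\nabla$ the connection of $g$, define for another metric $G$
$$W_\rho=G^{\mu\nu}(\nabla_\mu G_{\nu\rho}-\tfrac12\nabla_\rho G_{\mu\nu}),\qquad\mathcal R(G)=-2\,\mathrm{Ric}(G)+\nabla^G_\alpha W_\beta+\nabla^G_\beta W_\alpha+2\Theta.$$
By [S, Lemma 2.1],
$$\mathcal R(G)=G^{\mu\nu}\nabla_\mu\nabla_\nu G+Q_G(\nabla G,\nabla G)+Q_0(x,G),\qquad Q_0(x,g)=-2T.$$
Here, with $X_{\mu\alpha\beta}=\nabla_\mu G_{\alpha\beta}$ and indices raised by $G$,
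$$Q(X,X)_{\alpha\beta}=\tfrac12X_{\alpha\mu\nu}X_\beta{}^{\mu\nu}+X_{\mu\nu\alpha}X^{\nu\mu}{}_\beta-X_{\mu\nu\alpha}X^{\mu\nu}{}_\beta-X_{\alpha\mu\nu}X^{\mu\nu}{}_\beta-X_{\beta\mu\nu}X^{\mu\nu}{}_\alpha.\tag{4.1}$$
The Cauchy data of $G$ are equivalent to its lapse, shift, induced data and $W|_\Sigma$. These can be prescribed freely.

Let $\mathcal R(G)=-2X$, with $G$ uniformly close to $g$. We use two classical facts [R].

**(G1)** Suppose $X$ is trace-free and divergence-free for $G$. Suppose $W=0$ and $\Phi=X^\perp$ on a fixed neighbourhood of $J^-(\mathcal K)\cap\Sigma$ in $\Sigma$. Then $\mathrm{Ric}(G)=X$ near $J_G^-(\mathcal K)$. Indeed, $W$ solves a homogeneous wave equation there with zero data.

**(G2)** Suppose $X$ and $T$ are supported in $J^+(\overline\Omega)$, and the Cauchy data of $G$ and $g$ agree outside $\Omega$. Then $G=g$ outside $J^+(\overline\Omega)$, by uniqueness. In particular $J_G^+(\overline\Omega)\subset J^+(\overline\Omega)$.

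### 4.2. A transport estimate without loss of derivatives

Let $V\subset\Sigma$ be a compact smooth domain, and let $\phi\in C^\infty(V)$ with $d\phi\ne0$. Consider the future null geodesics whose momenta restrict to $d\phi$ on $T\Sigma$. Call $\phi$ *regular* if they define an embedding $[0,\tau]\times V\to M$. This condition is open in the $C^2$ topology on metrics.

On the resulting *tube*, transporting $\phi$ along the geodesics gives a solution $u$ of the eikonal equation. Put $L=\nabla u$ and $H=\nabla^2u$.

**Lemma 4.1.** *If $w$ is supported in the tube over a fixed compact subset of $\operatorname{int}V$, then for integers $s\ge0$*
$$\|H^{\mu\nu}\nabla_\mu\nabla_\nu w\|_s\lesssim[w]_s+\|\bar\partial Lw\|_s,\tag{4.2}$$
$$[w]_s(t)\lesssim[w]_s(0)+\int_0^t[Lw]_s.\tag{4.3}$$
*For $s=0$, the constants depend only on $C^2$ bounds for the metric and the tube coordinates, and on a $C^3$ bound for $u$.*

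*Proof.* By a partition of unity constant along $L$, we may work in coordinates $(t,u,y^1,y^2)$ with $Ly^a=0$. Then $L$ is a nonzero multiple of $\partial_t$. Also $g^{uu}=g^{ua}=0$, and $(g^{ab})$ is positive definite. Thus
$$\Box w=g^{ab}\partial_a\partial_bw+\ell(\bar\partial Lw,\bar\partial w).$$
Since $H(L,\cdot)=0$, we have $H^{u\nu}=0$. So $H^{\mu\nu}\nabla_\mu\nabla_\nu w=\ell(\partial_y^2w,\bar\partial Lw,\bar\partial w)$.

The elliptic estimate on the surfaces $\{t,u=\mathrm{const}\}$ gives (4.2) for $s=0$. Commuting with $s$ spatial derivatives adds only $\|\partial_y^2w\|_{s-1}$, so induction gives the general case.

Finally,
$$L\Box w=\Box Lw-2H^{\mu\nu}\nabla_\mu\nabla_\nu w+\ell(\nabla w),\qquad\nabla_L\nabla w=\nabla Lw+\ell(\nabla w).$$
The transport estimate, (4.2) and Grönwall's inequality give (4.3). ∎

## 5. From null dust to vacuum

Let $u_A$ come from regular phases $\phi_A$ on $V_A$. Put $\mathcal T_A=2\nabla_{L_A}+\Box u_A$. Let $a_A$ solve $\mathcal T_Aa_A=0$, with initial support $K_A\subset\Omega\cap\operatorname{int}V_A$. Put $\mathcal C_A=\operatorname{supp}a_A$.

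**Proposition 5.1.** *Let $T=\sum a_A^2du_A^2$. Assume that $\mathrm{Ric}(g)=T$ near $J^-(\mathcal K)$, that $du_A\wedge du_B\ne0$ on $\mathcal C_A\cap\mathcal C_B$ for $A\neq B$, and that $T$ is positive definite at a point of $\Omega$. Then there are metrics $g_\lambda$ on $M$ that satisfy (1.1), are vacuum near $\mathcal K$, and equal $g$ outside $J^+(\overline\Omega)$.*

Note that $T^\perp=\sum\mathfrak t_A$, and that positive definiteness is the spanning condition of §3.2. Fix cutoffs $\chi_A$, constant along $L_A$, equal to $1$ near $\mathcal C_A$, and supported over $\operatorname{int}V_A$.

### Step 1. Set-up

Define profiles on $M$ using $\mathcal C_A$ in place of $K_A$. For large $R$, the rescaling in §3.1 gives (3.1) on every $\Sigma_t$. It also makes $m\cdot du$ non-null for mixed $m$ of degree at most $d$. Indeed, in $\sum m_Am_Bg^{-1}(du_A,du_B)$ the diagonal terms vanish, and the term with the two largest indices dominates. Hence
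$$\mathcal L_0=\sum g^{-1}(du_A,du_B)\partial_A\partial_B$$
kills means and pure parts, and is invertible on mixed parts.

We construct polynomials in $\lambda$,
$$G=g+\lambda\Big(g_1(x)+\sum F_A\Big)+\lambda^2G_2+\cdots,\qquad U_A=u_A+\lambda w_{A,1}(x)+\cdots.$$
The coefficients of $G$ are profiles, and those of $U_A$ are independent of $\theta$. We evaluate at $\theta=U/\lambda$, so now $D=\nabla+\lambda^{-1}\sum dU_A\partial_A$. Throughout the construction:

* $F_A$ is pure and trace-free, annihilates $L_A$, and restricts on $\Sigma$ to the tensor of §3.1;
* $2L_Aw_{A,1}=g_1(L_A,L_A)$ on $\mathcal C_A$;
* $U_A|_\Sigma=\phi_A$, and the Cauchy data of $G-g$ vanish outside $\Omega$.

The induced data $z$ are therefore oscillating data. On $\mathcal C_A$,
$$G^{-1}(dU_A,dU_A)=-\lambda\sum_{B\ne A}F_B(L_A,L_A)+O(\lambda^2).\tag{5.1}$$
Explicitly,
$$\begin{aligned}\mathcal R(G)={}&\lambda^{-2}\sum G^{-1}(dU_A,dU_B)\partial_A\partial_BG+\lambda^{-1}\sum G^{\mu\nu}(2\nabla_\mu U_A\nabla_\nu+\nabla_\mu\nabla_\nu U_A)\partial_AG\\&+G^{\mu\nu}\nabla_\mu\nabla_\nu G+Q_G(DG,DG)+Q_0(x,G).\end{aligned}\tag{5.2}$$
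We arrange the following by induction on $j\ge1$:

* $(a_j)$ $\mathcal R(G)=O(\lambda^j)$ on $M$.
* $(b_j)$ The mean and the pure parts of $W$ are $O(\lambda^j)$ on $\Sigma$.
* $(c_j)$ $\langle\Phi(z)\rangle=\Phi(\gamma,k)-T^\perp+O(\lambda^j)$.

### Step 2. The leading term

Extend the tensor of §3.1 by zero in the normal direction, and propagate it by $\mathcal T_AF_A^0=0$. It stays trace-free, annihilates $L_A$, and satisfies $\langle|F_A^{0\prime}|^2\rangle=4a_A^2$. Put
$$F_A=F_A^0+\beta_A\,du_A^2,\qquad\mathcal T_A\beta_A'=2a_A^2-\tfrac12|F_A^{0\prime}|^2,\qquad\beta_A|_\Sigma=0,\qquad\langle\beta_A\rangle=0.\tag{5.3}$$
Take $g_1=0$ and $U_A=u_A$. The $\lambda^{-1}$ term of (5.2) vanishes. By (4.1) and (5.1), the non-mixed part of the $\lambda^0$ term is
$$\sum\big(\mathcal T_AF_A'+\tfrac12|F_A'|^2du_A^2\big)-2T=0.$$
Choose $G_2$ to cancel the mixed part. This gives $(a_1)$. The polarization of $F_A$ gives $(b_1)$, and Lemma 3.1(i) gives $(c_1)$.

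### Step 3. The induction

Assume $(a_j)$–$(c_j)$, and let $r$ be the $\lambda^j$ coefficient of $\mathcal R(G)$. Make the changes
$$G\to G+\lambda^jh+\lambda^{j+1}\sum p_A+\lambda^{j+2}q,\qquad U_A\to U_A+\lambda^jw_A.$$
Here $h$ is independent of $\theta$, $p_A$ is pure, $q$ is mixed, and
$$2L_Aw_A=\chi_Ah(L_A,L_A),\qquad w_A|_\Sigma=0.\tag{5.4}$$
At order $\lambda^{j-1}$, (5.2) changes by $\sum(2L_Aw_A-h(L_A,L_A))F_A''=0$. At order $\lambda^j$, using (5.1), it changes by
$$\mathcal L_0q+\Box h+\sum_A\big(\mathcal T_Ap_A'+\mathcal N_Ap_A+(\Box w_A)F_A'\big)+\ell(h,\nabla h,dw)+(\text{mixed terms linear in }p).$$
The coefficients of $\ell$ are profiles. Omitting the index $A$, (4.1) gives
$$\begin{aligned}\mathcal Np&=-p(L,L)F''+2Q(du\otimes F',du\otimes p')\\&=-p(L,L)F''+(F'\cdot p')\,du^2-du\otimes y-y\otimes du,\qquad y_\alpha=F'_\alpha{}^\mu p'_{\mu\nu}L^\nu.\end{aligned}$$

When $j=1$ there is one more term at this order, namely $\sum c_AF_A''$, with $c_A(x)$ quadratic in $(h,dw_A)$. We cancel it at the end by adding $\lambda^2\hat w_A$ to $U_A$, where $2L_A\hat w_A=-c_A$ and $\hat w_A|_\Sigma=0$. This changes $DG$ only by $O(\lambda^2)$, so it does not affect $(b_2)$ or $(c_2)$.

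The mixed part can be cancelled by $q$. So $(a_{j+1})$ reduces to (5.4) together with
$$\begin{aligned}\Box h+\ell(h,\nabla h,dw,p)&=-\langle r\rangle,\\\mathcal T_Ap_A'+(\mathcal N_Ap_A)^A+(\Box w_A)F_A'+\ell_A(h,\nabla h,dw)&=-r^A.\end{aligned}\tag{5.5}$$

*Only finitely many harmonics occur.* Consider the bundles of symmetric tensors
$$\mathcal E_0=S^2T^*M\ \supset\ \mathcal E_1=\{p:p(L,\cdot)=0\}\ \supset\ \mathcal E_2=\mathbb R\,du^2\ \supset\ \mathcal E_3=0.$$
They are parallel along $L$. The formula for $\mathcal N$ shows that it maps $\mathcal E_i$-valued profiles to $\mathcal E_{i+1}$-valued profiles.

Let $\mathcal P_n$ be the space of mean-zero trigonometric polynomials of degree at most $n$. Let $n$ bound the degrees of $F_A$, $\ell_A$, $r^A$ and $p_A|_\Sigma$. The finite-rank bundle
$$\mathcal E_0\otimes\mathcal P_n+\mathcal E_1\otimes\mathcal P_{2n}+\mathcal E_2\otimes\mathcal P_{3n}$$
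is preserved by $\nabla_L$, by $\partial_\theta^{\pm1}$, and by $p\mapsto(\mathcal Np)^A$. The second equation of (5.5) is thus an ODE along $L_A$ in this bundle. So the degrees stay bounded independently of $R$.

*The system (5.4)–(5.5) is solvable for any smooth data.* Given $Y=(dw,p)$, solve the first equation of (5.5) for $h$. Then solve (5.4) for a new $w$, and the second equation for a new $p$. Differences of iterates have zero data, and the energy estimate and (4.3) give
$$[h]_s\lesssim\|Y\|_s+\int_0^t\|Y\|_s,\qquad[w_{\rm new}]_s+\|p_{\rm new}\|_s\lesssim\int_0^t\|Y\|_s.$$
The iteration therefore converges on $[0,\tau]$ for every $s$. The equations give smoothness in $t$. The profile $p_A$ is supported in $\mathcal C_A$ if its data are.

*Choice of data.* Prescribe $h|_\Sigma$ to be a tangential tensor $h^\top$. Choose the tangential part of $\nabla_{\mathbf n}h$ so that the linearized second fundamental form equals a prescribed $\kappa$.

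The mean of $W$ changes at order $\lambda^j$ by $\operatorname{div}h-\frac12d\operatorname{tr}h$. The remaining components of $\nabla_{\mathbf n}h$ can give this any value on $\Sigma$. The pure part changes by
$$p_A'(L_A,\cdot)-\tfrac12(\operatorname{tr}p_A')\,du_A+\ell_A(h^\top),$$
because $dw_A|_\Sigma=\ell(h^\top)$ by (5.4). This expression is surjective in $p_A'$. So $(b_{j+1})$ holds with
$$p_A|_\Sigma=p_A^0+\ell_A(h^\top)+b_AF_A,$$
where $p_A^0$ is fixed and the function $b_A$ is free.

The induced data change as in Lemma 3.1(ii). Thus $(c_{j+1})$ becomes an equation (3.4) for $(h^\top,\kappa,b)$, whose right side is smooth and supported in $\overline\Omega$. Solving it completes the induction.

### Step 4. The Einstein equations hold to high order

Stop at $j=K$, a large absolute constant. Let $\mathcal D$ be the open set of points whose causal past misses $\operatorname{supp}\Theta$. It contains $J^-(\mathcal K)$. We claim that $W=O(\lambda^{K-1})$ in $\mathcal D$.

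There the Bianchi identity gives
$$(\Box_G+\mathrm{Ric}(G))W=O(\lambda^{K-1}).$$
We know that $W=O(\lambda)$, and hence $\mathrm{Ric}(G)=O(1)$. The leading term of $\nabla^G-\nabla$ is a sum of pure tensors $C_A$ with $C_A(L_A,\cdot)=0$.

Together with (5.1), this shows that the operator equals $\lambda^{-2}\mathcal L_0+\lambda^{-1}\mathcal L_1+\mathcal L_2+\cdots$, where:

* $\mathcal L_1X=\mathcal T_AX'+(\text{mixed})$ if $X$ is pure with index $A$;
* $\mathcal L_1X=0$ and $\langle\mathcal L_2X\rangle=\Box X+\ell(X,\nabla X)$ if $X$ is independent of $\theta$.

Suppose $W=\lambda^jW_j+\lambda^{j+1}W_{j+1}+\cdots$, with $1\le j\le K-2$. Order $\lambda^{j-2}$ shows that $W_j$ has no mixed part. Order $\lambda^{j-1}$ gives $\mathcal T_A(W_j^A)'=0$, so $W_j^A=0$ by $(b_K)$. Thus $W_j$ is independent of $\theta$, and the same order shows that $W_{j+1}$ has no mixed part. The mean at order $\lambda^j$ is now a homogeneous wave equation for $W_j$.

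By $(b_K)$, $W_j|_\Sigma=0$. On $\Sigma$ we then have $\mathrm{Ric}(G)=O(\lambda^j)$, and the leading coefficient has mean $\nabla_{(\alpha}W_{j\,\beta)}$. By $(c_K)$, the normal components of its trace reversal vanish. This says that $\nabla_{\mathbf n}W_j=0$. Hence $W_j=0$ in $\mathcal D$, and the claim follows by induction.

Consequently $\mathrm{Ric}(G)=O(\lambda^{K-2})$ in $\mathcal D$, and $\Phi(z)=O(\lambda^{K-2})$ on $\mathcal D\cap\Sigma$.

### Step 5. Exact initial data

Let $\tilde g$ be $G$ evaluated at $\theta=U/\lambda$. Take $\chi\in C_c^\infty(\mathcal D\cap\Sigma)$ equal to $1$ near $J^-(\mathcal K)\cap\Sigma$. Correct the induced data by Proposition 3.2 with $r=-\chi\Phi(z_\lambda)$. Keep the lapse and shift, and replace $W|_\Sigma$ by $(1-\chi)W|_\Sigma$.

This defines Cauchy data for a metric $\tilde g+v$. They satisfy the hypotheses of (G1) and (G2) with $X=0$. Only absolute powers of $\lambda$ are lost, so for $K$ large
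$$\|\bar\partial v\|_4(0)\le\lambda^7.\tag{5.6}$$

### Step 6. A uniform linear estimate

Put $\tilde\Box=\tilde g^{\mu\nu}\nabla_\mu\nabla_\nu$. Its coefficients are uniformly Lipschitz. The linearization of $\mathcal R$ at $\tilde g$ is
$$P_\lambda v=\tilde\Box v-\lambda^{-1}\sum v(L_A,L_A)F_A''+O(1)\bar\partial v.$$
We claim that, uniformly in $\lambda$,
$$\|v\|_0(t)\lesssim\|\bar\partial v\|_0(0)+\int_0^t\|P_\lambda v\|_0.\tag{5.7}$$

Let $Z_A=\lambda^{-1}\partial_AG$, evaluated at $\theta=U/\lambda$. Differentiating $(a_K)$ in $\theta_A$ gives $P_\lambda Z_A=O(1)$. Also $Z_A=O(1)$ and $\nabla Z_A=\lambda^{-1}du_A\otimes F_A''+O(1)$. Hence, for a scalar function $w$,
$$P_\lambda(wZ_A)=2\lambda^{-1}(L_Aw)F_A''+(\tilde\Box w)Z_A+O(1)\bar\partial w.$$

Let $\mathsf J$ be a spatial mollifier at scale $\lambda$, built from convolutions in charts. Decompose $v=v_0+\sum w_AZ_A$, where
$$2L_Aw_A=\mathsf J\sigma_A,\qquad\sigma_A=\chi_Av_0(L_A,L_A),\qquad w_A|_\Sigma=0.$$
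After substituting $v_0=v-\sum w_BZ_B$, this is a linear transport system with bounded coupling. So it determines the $w_A$. We obtain
$$\tilde\Box v_0=P_\lambda v+\lambda^{-1}\sum(\sigma_A-\mathsf J\sigma_A)F_A''-\sum(\tilde\Box w_A)Z_A+O(1)(\bar\partial v_0,\bar\partial w).$$

Put $e_1=\|\bar\partial v_0\|_0$ and $e_2=\sum([w_A]_0+\lambda\|w_A\|_2)$. The mollifier satisfies
$$\lambda^{-1}\|\sigma-\mathsf J\sigma\|_0+\lambda\|\mathsf J\sigma\|_2\lesssim\|\sigma\|_1.$$
The transport equation converts time derivatives of $w_A$ into spatial ones, so $\lambda\|\nabla^2w_A\|_0\lesssim e_1+e_2$. Since $\tilde g-g=O(\lambda)$, it follows that
$$\|\tilde\Box v_0\|_0\lesssim\|P_\lambda v\|_0+e_1+e_2.\tag{5.8}$$

Next, normalize the principal parts of $\Box$ and $\tilde\Box$ in a chart as $\partial_t^2+c^{i\mu}\partial_i\partial_\mu$ and $\partial_t^2+\tilde c^{i\mu}\partial_i\partial_\mu$, with $i$ spatial. Then
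$$(\partial_t^2+c^{i\mu}\partial_i\partial_\mu)\mathsf J\sigma=\mathsf J(\partial_t^2+\tilde c^{i\mu}\partial_i\partial_\mu)\sigma+[\tilde c^{i\mu}\partial_i,\mathsf J]\partial_\mu\sigma+(c-\tilde c)^{i\mu}\partial_i\mathsf J\partial_\mu\sigma.$$
The Friedrichs lemma and $c-\tilde c=O(\lambda)$ give $[\mathsf J\sigma_A]_0\lesssim e_1+\|\tilde\Box v_0\|_0$. By the energy estimate for $\tilde\Box$, by (4.3), and by the $H^2$ transport estimate,
$$(e_1+e_2)(t)\lesssim\|\bar\partial v\|_0(0)+\int_0^t\big(e_1+\|\tilde\Box v_0\|_0\big).$$
Now (5.8) and Grönwall's inequality prove (5.7), since $\|v\|_0\lesssim e_1+e_2$.

### Step 7. The exact solution

Solve $\mathcal R(\tilde g+v)=0$ with the data of Step 5. Put
$$\mathcal E=\sum_{i=0}^4\lambda^{i+1}\|\bar\partial v\|_i,\qquad\mathcal F=\|v\|_0+\mathcal E,$$
and assume as a bootstrap that $\mathcal F\le\lambda^6$. Sobolev embedding at scale $\lambda$ gives $|\partial_x^i\bar\partial v|\lesssim\lambda^{7/2-i}$ for $i\le2$.

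The equation has the form
$$(\tilde g+v)^{\mu\nu}\nabla_\mu\nabla_\nu v=-\mathcal R(\tilde g)+B_1\nabla v+\lambda^{-1}B_0v,$$
where $B_0,B_1$ are smooth functions of $(x,U/\lambda,\lambda,v,\nabla v)$. In particular $|\nabla^2v|\lesssim\lambda^{5/2}$.

Divide by the coefficient of $\partial_t^2$ and commute with $(\lambda\partial_x)^i$ for $i\le4$. We have $(\lambda\partial_x)^l\tilde g=O(\lambda)$ for $l\ge1$. So the energy estimate gives
$$\mathcal E(t)\lesssim\mathcal E(0)+\lambda^K+\int_0^t\mathcal F.$$
On the other hand,
$$P_\lambda v=-\mathcal R(\tilde g)+O\big(|v||\nabla^2v|+|\nabla v|^2+\lambda^{-1}|v|^2\big),$$
so $\|P_\lambda v\|_0\lesssim\lambda^K+\mathcal F$. With (5.6) and (5.7), we get $\mathcal F(t)\lesssim\lambda^7+\int_0^t\mathcal F$.

Thus $\mathcal F\lesssim\lambda^7$, and the bootstrap closes. The metric $g_\lambda=\tilde g+v$ exists and is smooth on $M$. It satisfies (1.1) and
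$$\nabla g_\lambda=\sum du_A\otimes F_A'(x,U_A/\lambda)+O(\lambda).\tag{5.9}$$
Facts (G1) and (G2) complete the proof of Proposition 5.1. ∎

## 6. From Vlasov matter to null dust

Let $S^*\Sigma$ be the unit cosphere bundle of a fixed metric $|\cdot|_0$. For $\xi\in S^*\Sigma$, let $c_\xi$ be the affinely parametrized future null $G$-geodesic whose momentum restricts to $\xi$. A finite signed measure $\nu$ on $S^*\Sigma$ defines a trace-free, divergence-free tensor $T_\nu[G]$ by
$$\int_MT_\nu[G]\cdot\Psi\;d\mathrm{vol}_G=\iint\Psi(\dot c_\xi,\dot c_\xi)\,ds\,d\nu(\xi).$$
By Liouville's theorem, the Vlasov tensor is $T_\nu[g]$, where $\nu$ is the radial pushforward of $|\xi|_0f\,dx\,d\xi$. This $\nu$ is a smooth density.

A *beam* is the pushforward of a smooth density $\sigma$ under $x\mapsto d\phi/|d\phi|_0$. We require $\phi$ to be regular on $V$, and $\sigma$ to be compactly supported in $\Omega\cap\operatorname{int}V$. For a beam,
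$$T_\nu[G]=\rho\,du^2,\qquad L\rho+\rho\,\Box_Gu=0,\qquad\rho\,|d\phi|_{\gamma'}|d\phi|_0\,d\mathrm{vol}_{\gamma'}=\sigma\ \text{ on }\Sigma,$$
where $\gamma'$ is the metric induced by $G$.

A *family* of beams $\nu_\omega$ is indexed by a compact metric space. We require that $(\phi_\omega,\sigma_\omega)$ is continuous in $C^\infty$. We also require that $V$, and a compact subset of $\Omega\cap\operatorname{int}V$ containing $\operatorname{supp}\sigma_\omega$, are locally constant in $\omega$.

**Proposition 6.1.** *Let $\nu=\int\nu_\omega\,d\varpi(\omega)$ and $T=T_\nu[g]$. Assume that $\mathrm{Ric}(g)=T$ near $J^-(\mathcal K)$, and that $T$ is positive definite at a point of $\Omega$. Let $\varpi_j\to\varpi$ weak-$*$ as signed measures.*

*Then for large $j$ there are smooth functions $\psi_j\to0$ on $S^*\Sigma$ and smooth metrics $g_j\to g$ in $C^2$ with the following properties. With $\nu_j=(1+\psi_j)\int\nu_\omega\,d\varpi_j$, we have $\mathrm{Ric}(g_j)=T_{\nu_j}[g_j]$ near $J^-_{g_j}(\mathcal K)$, and $T_{\nu_j}[g_j]\to T$ uniformly. Also $g_j=g$ outside $J^+(\overline\Omega)$.*

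*Proof. Initial data.* Put $\xi_\omega=d\phi_\omega/|d\phi_\omega|_0$ and $\psi_Y(\xi)=Y\cdot(1,-\xi/|\xi|_\gamma)$. Apply Lemma 2.2 with
$$\Xi_j=\Phi(\gamma,k)-T^\perp+\int(1+\psi_Y(\xi_\omega))\,(|\xi_\omega|_{\gamma'},-\xi_\omega)\,\frac{\sigma_\omega}{d\mathrm{vol}_{\gamma'}}\,d\varpi_j.$$
In the limit, $\partial_Y\Xi$ is the matrix of $T$ in an orthonormal frame. It is therefore invertible on an open set. We obtain $(\gamma_j,k_j)$ and $\psi_j=\psi_{Y_j}$ solving the constraints. Complete these to Cauchy data using the lapse and shift of $g$, and $W=0$.

*The iteration map.* Let $\mathcal B$ be the set of smooth symmetric tensors $X$ with $\sup_t\|X-T\|_{10}\le\delta$. Take $\delta$ small and $j$ large. By Cauchy stability, $\mathcal R(G)=-2X$ has a solution $G[X]$ on $M$ with these data. It is close to $g$ in $\bigcap_{i\le2}C^i_tH^{11-i}$. So all beams stay regular, and the constants in Lemma 4.1 for $s=0$ are uniform.

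Put $\mathcal M(X)=T_{\nu_j}[G[X]]$. We claim that on $\mathcal B$, uniformly in $j$,
$$\|\mathcal M(X)-\mathcal M(\tilde X)\|_0(t)\le C\int_0^t\|X-\tilde X\|_0,\qquad\|\mathcal M(X)\|_s(t)\le C_s\Big(1+\int_0^t\|X\|_s\Big).\tag{6.1}$$
The $\varpi_j$ have bounded total variation, so it suffices to treat one beam. Let $\chi$ be a cutoff on its tube, constant along $L$ and equal to $1$ near $\operatorname{supp}\rho$. In the two estimates below, $L$, $H$ and $[\cdot]_0$ refer to $G$.

*The first estimate.* Differentiate along the segment from $X$ to $\tilde X$. Then $\Box_G\dot G=-2\dot X+\ell(\bar\partial\dot G)$ and $2L\dot u=\dot G(L,L)$, with zero data. The energy estimate and (4.3) give
$$\|\bar\partial\dot G\|_0+[\chi\dot u]_0\lesssim\int_0^t\|\dot X\|_0.$$
Moreover $L\dot\rho+\dot\rho\,\Box_Gu=-\rho\,\Box_G\dot u+\ell(d\dot u,\bar\partial\dot G)$, with right side supported in $\operatorname{supp}\rho$. So $\|\dot\rho\|_0$ obeys the same bound.

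*The second estimate.* Take norms on the sections of the tube, which are uniformly Lipschitz domains. Put $A_s=1+\|\bar\partial G\|_s+\|du\|_s$. Moser estimates for the reduced equation, and for $L^\mu\partial_\mu\partial_\alpha u=-\frac12\partial_\alpha G^{\mu\nu}\partial_\mu u\,\partial_\nu u$, give
$$A_s\lesssim1+\int_0^t\|X\|_s,\qquad\|H\|_{s-1}\lesssim A_s.$$

Let $\eta=G^{\mu\nu}\nabla_\mu\nabla_\nu u=\Box_Gu+W(L)$. The Raychaudhuri equation is $L\Box_Gu=-H^{\mu\nu}H_{\mu\nu}-\mathrm{Ric}(L,L)$. The reduced equation gives $\mathrm{Ric}(L,L)=(X+\Theta)(L,L)+L(W(L))$. Hence
$$L\eta=-H^{\mu\nu}H_{\mu\nu}-(X+\Theta)(L,L).$$

Apply $\chi\partial^\alpha$, where $\partial^\alpha$ is spatial of order at most $s$. Put $B_s=\sum_{|\alpha|\le s}\|\chi\partial^\alpha\eta\|_0$. Moser estimates bound all resulting terms by $A_s+B_s+\|X\|_s$, except $2H^{\mu\nu}\partial_\mu\partial_\nu w$ with $w=\chi\partial^\alpha u$.

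Differentiating the definition of $\eta$ gives $[w]_0\lesssim A_s+B_s$. Differentiating the eikonal equation expresses $L\partial^\alpha u$ through at most $s$ derivatives of $G$ and $s-1$ derivatives of $du$. So $\|\bar\partial Lw\|_0\lesssim A_s$. By (4.2), the exceptional term is also bounded by $A_s+B_s$.

Grönwall's inequality gives $B_s\lesssim1+\int_0^t\|X\|_s$. The equation $L\rho=-\rho(\eta-W(L))$ gives the same bound for $\|\rho\|_s$. This proves (6.1).

*The fixed point.* Let $X_0=T$ and $X_{i+1}=\mathcal M(X_i)$. As $j\to\infty$ we have $G[T]\to g$, $\psi_j\to0$ and $\varpi_j\to\varpi$. So $\epsilon_j=\sup_t\|X_1-X_0\|_0\to0$. While the iterates remain in $\mathcal B$, (6.1) gives, after enlarging $C_s$,
$$\|X_{i+1}-X_i\|_0\le\epsilon_j(Ct)^i/i!,\qquad\|X_i\|_s\le C_se^{C_st}.$$
By interpolation, for large $j$ they never leave $\mathcal B$, and they converge in every $C^0_tH^s$. The limit $X$ tends to $T$ in these norms as $j\to\infty$. The evolution equations for $(G,du,\rho)$ give smoothness in $t$. Put $g_j=G[X]$ and apply (G1) and (G2). ∎

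**Lemma 6.2.** *Suppose the geodesic of $\xi_0\in S^*\Sigma$ has no point in $M$ conjugate to its initial point. Then a neighbourhood of $\xi_0$ has coordinates $(x,\omega)\mapsto d\phi_\omega(x)/|d\phi_\omega(x)|_0$, where $x$ lies in a ball, $\omega$ lies in a disc, and all the $\phi_\omega$ are regular.*

*Proof.* Take normal coordinates in which $\xi_0$ is a positive multiple of $dx^3$ at $0$. Put
$$\phi_\omega=x^3+\omega_1x^1+\omega_2x^2+\tfrac c2|x|^2.$$
This gives coordinates near $\xi_0$. It remains to choose $c$ so that, for $\omega=0$, no nonzero Jacobi field $Y$ of the congruence becomes parallel to $L$ along the central geodesic. The flow map is then an embedding on a thin tube, for all small $\omega$.

Since $g(Y,L)$ is constant, it suffices to consider $Y\perp L$. In a parallel frame of $L^\perp/L$, these fields are given by a matrix $A_1(s)+cA_2(s)$. Here $A_1,A_2$ are independent of $c$, with $A_1(0)=I$, $A_2(0)=0$ and $A_2'(0)=I$.

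For small $s$ the matrix equals $(1+cs)(I+O(s))$, uniformly in $c\ge0$. For the remaining $s$, the matrix $A_2(s)$ is invertible by hypothesis. So any large $c$ works. ∎

**Proposition 6.3.** *Let $\nu\ge0$ be a nonzero smooth density, compactly supported over $\Omega$, whose support satisfies the hypothesis of Lemma 6.2. Assume $\mathrm{Ric}(g)=T_\nu[g]$ near $J^-(\mathcal K)$. Then $(g,T_\nu[g])$ is a limit in $C^2\times C^0$ of pairs satisfying the hypotheses of Proposition 5.1. Their phases are defined on balls, and their metrics equal $g$ outside $J^+(\overline\Omega)$.*

*Proof.* The tensor $T_\nu[g]$ is positive definite at any point of $\Sigma$ over which $\nu\ne0$. Write $\nu=\nu^1+\dots+\nu^n$, with each $\nu^i\geq0$ compactly supported in a chart $\mathcal O_i$ from Lemma 6.2. We discretize one chart at a time, keeping different beams disjoint.

At stage $l$, the measure consists of finitely many nonnegative beams and of smooth pieces $\nu^l,\dots,\nu^n\ge0$. The supports of the beams in $S^*\Sigma$ are disjoint from each other and from the supports of the smooth pieces.

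Choose $\chi\in C_c^\infty(\mathcal O_l;[0,1])$ equal to $1$ near $\operatorname{supp}\nu^l$. In the chart $\mathcal O_l$, write
$$\nu^l=\int\nu_\omega\,d\omega,\qquad\chi\sum_{i>l}\nu^i=\int\tilde\nu_\omega\,d\omega.$$
Replace the first integral by its Riemann sum on the grid $j^{-1}\mathbb Z^2$. Choose smooth functions $\beta_j(\omega)\in[0,1]$, equal to $1$ near the grid, with $\int\beta_j\,d\omega\to0$. For $i>l$, replace $\nu^i$ by $(1-\chi\beta_j)\nu^i$. This amounts to subtracting $\int\tilde\nu_\omega\beta_j\,d\omega$.

Both operations perturb the weights of one fixed family of beams, and the perturbations tend to zero weak-$*$. So Proposition 6.1 applies. The factor $1+\psi_j$ preserves signs and supports. For large $j$, all phases stay regular and $T$ stays positive definite somewhere. We have reached stage $l+1$ with an arbitrarily small change.

After $n$ stages only disjoint beams remain. Apply Proposition 6.1 once more, replacing each density $\sigma$ by
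$$\sigma+j^{-1}\chi^2d\mathrm{vol}=\chi^2(\sigma+j^{-1}d\mathrm{vol}).$$
Here $\chi=1$ on $\operatorname{supp}\sigma$, and $\chi$ is supported close enough to $\operatorname{supp}\sigma$ to preserve disjointness. Each $\rho$ is now the square of a smooth function.

Finally, if $du_A$ and $du_B$ were parallel at a point of $\mathcal C_A\cap\mathcal C_B$, the two beams would share a geodesic. This contradicts disjointness. ∎

## 7. Proofs of Theorems 1 and 2

**Reduction to closed $\Sigma$.** In case (b), shrink $\Omega$ to a precompact connected smooth domain containing the initial support. Let $\mathcal K$ be a compact neighbourhood of $J^+(\overline\Omega)$. The metrics we construct will then extend by $g$ to all of $M$.

In case (a), enlarge $\mathcal K$ slightly. Multiply the initial matter by a compactly supported cutoff equal to $1$ near $J^-(\mathcal K)\cap\Sigma$, and transport it using $g$. This does not change $T$ near $J^-(\mathcal K)$.

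If $\Sigma$ is noncompact, choose a compact connected smooth domain $\Sigma'$ such that $[0,\tau]\times\operatorname{int}\Sigma'$ contains $J^-(\mathcal K)$ and the matter. Double $\Sigma'$, and extend the lapse, shift and spatial metric arbitrarily. We are now in the setting of §4. In case (a), let $\Omega$ be the whole closed manifold.

**Proof of Theorem 2.** The phases are regular on small neighbourhoods of the initial supports. Case (b) is then Proposition 5.1.

In case (a), choose the extension so that it contains a flat cylinder $[0,\tau]\times B_{\tau+2}$ in the added half. Near its centre, add four compactly supported beams with planar phases and linearly independent directions. They make $T$ positive definite at a point. They meet neither the other beams nor $J^-(\mathcal K)$. Proposition 5.1 now applies. ∎

**Proof of Theorem 1.** If the truncated matter vanishes, take $g_j=g$. Otherwise Proposition 6.3 gives dust pairs $(g^{(j)},T^{(j)})\to(g,T)$ in $C^2\times C^0$. Apply Proposition 5.1 to each pair. It remains to bound (5.9) independently of $j$. Below, norms refer to a fixed Riemannian metric on $M$.

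The phases are defined on balls. So $F_A^0=\sqrt8\,a_Ae_A\sin\theta_A$, with $e_A$ parallel along $L_A$. Then (5.3) gives
$$\beta_A'=-a_A\cos2\theta_A\int a_A\,ds,$$
where the integral runs along $L_A$ from $\Sigma$.

Parallel transport along these geodesics is bounded uniformly in $j$. Also $\sum a_A^2|du_A|^2\lesssim|T^{(j)}|\lesssim1$. Hence $X_A=du_A\otimes F_A'$ satisfies $|X_A|\lesssim|a_A||du_A|$, and
$$\sum_A\sup_\theta|X_A|^2\le C$$
with $C$ independent of $j$ and $R$.

At each point of $M$, the $X_A$ are independent mean-zero random variables on the torus of angles $\theta$. Hoeffding's inequality gives $\langle|\sum X_A|^{2q}\rangle\le C_q$ for every integer $q\ge1$.

For the $j$-th pair, take $d\ge4j$ in (3.1). For $q\le j$, the profile $|\sum X_A|^{2q}$ has degree at most $d$. Nonstationary phase and (5.9) give
$$\lim_{\lambda\to0}\int_M|\nabla g_\lambda|^{2q}=\int_M\Big\langle\Big|\sum X_A\Big|^{2q}\Big\rangle\le C_q'.$$
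Choose $\lambda_j$ so small that $g_j=g^{(j)}_{\lambda_j}$ is uniformly within $1/j$ of $g^{(j)}$, and that these integrals are at most $C_q'+1$ for all $q\le j$.

Then $g_j\to g$ uniformly, and $\partial g_j$ is bounded in every $L^p$ with $p<\infty$. Hence $\partial g_j\rightharpoonup\partial g$ in each of these spaces. The $g_j$ are vacuum near $\mathcal K$ and equal $g$ outside $J^+(\overline\Omega)$. ∎

## References

[B] G. A. Burnett, *The high-frequency limit in general relativity*, J. Math. Phys. 30 (1989).

[C] S. Czimek, *Characteristic gluing to extremal Kerr horizons and the third law of black hole thermodynamics in vacuum*, arXiv:2610.35836.

[CH] J. Corvino, L.-H. Huang, *Localized deformation for initial data sets with the dominant energy condition*, Calc. Var. PDE 59 (2020).

[CR] S. Czimek, I. Rodnianski, *Obstruction-free gluing for the Einstein equations*, arXiv:2210.09663.

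[HL1] C. Huneau, J. Luk, *High-frequency backreaction for the Einstein equations under polarized U(1) symmetry*, Duke Math. J. 167 (2018).

[HL2] C. Huneau, J. Luk, *High-frequency backreaction for the Einstein equations under U(1) symmetry: from Einstein–dust to Einstein–Vlasov*, arXiv:2506.21779.

[HL3] C. Huneau, J. Luk, *High-frequency solutions to the Einstein equations*, arXiv:2404.07659.

[IMOT] P. Isett, Y. Mao, S.-J. Oh, Z. Tao, *Integral formulas for under/overdetermined differential operators via recovery on curves and the finite-dimensional cokernel condition I*, arXiv:2509.04617.

[KU] C. Kehle, R. Unger, *Event horizon gluing and black hole formation in vacuum: the very slowly rotating case*, arXiv:2304.08455.

[LR] J. Luk, I. Rodnianski, *High-frequency limits and null dust shell solutions in general relativity*, arXiv:2009.08968.

[MOT] Y. Mao, S.-J. Oh, Z. Tao, *Initial data gluing in the asymptotically flat regime via solution operators with prescribed support properties*, arXiv:2308.13031.

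[MT] Y. Mao, Z. Tao, *Localized initial data for Einstein equations*, arXiv:2210.09437.

[R] H. Ringström, *The Cauchy Problem in General Relativity*, EMS, 2009.

[S] W.-X. Shi, *Deforming the metric on complete Riemannian manifolds*, J. Differential Geom. 30 (1989).

[Ta] M. Taylor, *Partial Differential Equations III*, Springer.

[T1] A. Touati, *Geometric optics approximation for the Einstein vacuum equations*, Comm. Math. Phys. 402 (2023).

[T2] A. Touati, *The reverse Burnett conjecture for null dusts*, arXiv:2402.17530.

[W] J. Wan, *Scalar curvature flexibility in the Riemannian Burnett compactness class*, arXiv:2608.08707.
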